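# On the Calabi–Yau theorem for Gaussian multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the complex Monge–Ampère equation on a compact Kähler manifold when the right-hand side is the multiplicative chaos of a log-correlated Gaussian field. The solution is Hölder continuous for every subcritical parameter $\gamma<\gamma_c$, however small the dimension of the chaos. For $\gamma$ in an explicit interval below $\gamma_c$ its Hölder exponent is exactly $2(1-\gamma/\gamma_c)^2$.

## 1 Introduction

### 1.1 The object of interest

Let $(X,\omega)$ be a compact connected Kähler manifold of complex dimension $n$, normalized so that $V:=\omega^n$ is a probability measure. Let $h$ be a Gaussian field on $X$ with covariance $\log\frac1{d(x,y)}+O(1)$. For $0<\gamma<\gamma_c:=2\sqrt n$ it has a nontrivial Gaussian multiplicative chaos [Kah]
$$M(dx)=\exp\Big[\gamma h(x)-\tfrac{\gamma^2}2\,\mathsf Eh(x)^2\Big]V(dx).\tag{1}$$

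For $n=1$ and the free field, $M$ is the area form of Liouville quantum gravity, so it is a random Kähler form. For $n\ge2$ it is only a volume form (see [DHKS]). By Yau's theorem [Yau], a *smooth* volume form determines a Kähler form in the class of $\omega$. The natural Kähler analogue of Liouville quantum gravity is therefore $\omega_\varphi:=\omega+i\partial\bar\partial\varphi\ge0$, where
$$\omega_\varphi^n=M/M(X),\qquad\sup\varphi=0.\tag{2}$$
Formally, this prescribes the Gaussian Ricci curvature $\operatorname{Ric}\omega-\gamma i\partial\bar\partial h$.

Ferrari, Klevtsov and Zelditch [FKZ] proposed to construct random Kähler metrics in all dimensions as limits of random Bergman metrics, and asked how smooth such metrics are. They work with path integrals. For the model (2) the corresponding questions are the following.

**Problem 1.** Does (2) have a solution for every $\gamma<\gamma_c$, and is it the limit of smooth metrics?

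**Problem 2.** What is the regularity of the solution?

The difficulty is that (2) is fully nonlinear, while $M$ is carried by a set of Hausdorff dimension $2n-\gamma^2/2$, which tends to $0$ as $\gamma\uparrow\gamma_c$. We know of no earlier work on (2) for $n\ge2$. The deterministic theory gives the following.

#### 1.1.1 Hölder continuous solutions [Ko3, Ph, DDG+, DN]

Kołodziej [Ko3] proved Hölder continuity for $L^p$ densities, $p>1$. Pham [Ph] proved it for measures with $\mu(B(x,r))\le Cr^{2n-2+\epsilon}$. His condition holds for $M$ only when $\gamma<2\sqrt n-2\sqrt{n-1}$, an interval that shrinks to a point as $n$ grows.

Dinh and Nguyên [DN], building on [DDG+], showed that a Hölder solution exists iff $u\mapsto\int u\,d\mu$ is Hölder continuous on normalized $\omega$-plurisubharmonic functions. Their Sobolev and Besov criteria for this property stop at the same threshold $2n-2$. The examples of smaller dimension known to us rely on special structure, such as products, holomorphic dynamics or generic real submanifolds [Vu].

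#### 1.1.2 Weak solutions [GZ1]

Guedj and Zeriahi [GZ1] found a possibly unbounded solution for every measure that charges no pluripolar set. Pluripolar sets are polar, so this applies to $M$ when $\gamma<2$. For $\gamma>2$ the chaos is carried by a polar set, and the argument fails. In that range even the linear equation $\Delta u=M-\mathrm{const}$ has no bounded solution.

### 1.2 Existence and regularity

We call $h$ *log-correlated* if its covariance satisfies conditions (K1)–(K3) of Section 2.1. They involve an exponent $\theta\in(0,1]$, which is $1$ for the usual fields. A version of our main result is as follows.

**Theorem 3.** *Let $h$ be log-correlated and $0<\gamma<\gamma_c$. Almost surely (2) has a unique continuous solution, and this solution is Hölder continuous. If $\gamma\ge\big(1-\frac{\sqrt\theta}{4n}\big)\gamma_c$, then the supremum of its Hölder exponents is almost surely*
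$$2\,(1-\gamma/\gamma_c)^2.$$

Theorem 11 restates this with an explicit exponent for every $\gamma$. Theorem 12 and Corollary 13 show that $\omega_\varphi$ is the limit of Yau's smooth solutions and, on a polarized manifold, of random Bergman metrics. Thus Problem 1 is solved, and so is Problem 2 near $\gamma_c$. For the remaining $\gamma$ we obtain only bounds on the exponent. We do not treat the critical chaos or the path integrals of [FKZ].

### 1.3 General position

A plurisubharmonic function can have a strong singularity only near a complex hypersurface. So we have to show that $M$ does not concentrate near any hypersurface, even one chosen with knowledge of $M$.

Our tool is Theorem 7. It says that, except with probability $e^{-m}$, one can delete $m$ small balls from a given set so that the remaining mass is bounded by a constant times the mass that a regularized chaos gives to the whole set. The error probability is exponentially small although $M$ has heavy tails, and this permits a union bound over hypersurfaces. The proof uses Shamov's description [Sh] of a chaos as a randomized shift of the field.

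Uniform estimates over families of sets were obtained earlier by Shmerkin and Suomala [SS] for spatially independent martingales, and by Falconer and Jin [FJ] for planar chaos with small $\gamma$.

### 1.4 Averaged Lelong numbers

The link with (2) is the average over $M$ of the Lelong numbers at scale $\delta$. Theorem 9 bounds it by $\delta^\tau$, for an explicit $\tau$, simultaneously for all $\omega$-plurisubharmonic functions. Theorem 10 turns such a bound into Hölder continuity with any exponent below $\tau/n$.

The arguments of [DDG+, DN] have $n+1$ in place of $n$, which would not give the exact exponent. For $L^p$ densities the corresponding sharp exponent was recently obtained in [P1, P2]. Our measures are singular, so we prove the statement that we need.

### 1.5 Organization of the paper

- Section 2 contains the assumptions and basic estimates.
- Section 3 states Theorems 7, 9 and 10 and deduces the results on (2) from them.
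- Sections 4, 5 and 6 prove these three theorems. Section 6 uses no probability.
- The Appendix lists the results of pluripotential theory that we quote.

### 1.6 Notation and standard assumptions

$B(x,r)$ is the open ball for the Riemannian distance $d$, and $\mathbb B_r$ is the ball of radius $r$ about $0$ in $\mathbb C^n$. We abbreviate plurisubharmonic to psh. Throughout, $0<\gamma<\gamma_c$ and
$$\varepsilon:=1-\frac\gamma{\gamma_c},\qquad\zeta:=\frac{(\gamma_c-\gamma)^2}2=2n\varepsilon^2,\qquad\sigma:=\min(\zeta,2).$$
Constants $c,C>0$ may change from line to line. They depend only on $(X,\omega)$, on $\gamma$, on the constants $A,\theta$ below, and on the exponents named in the statement at hand.

## 2 The setup

### 2.1 The field and its chaos

Let $h$ be a centered Gaussian field indexed by $L^2(V)$, with symmetric covariance kernel $K\in L^2(V\otimes V)$. We always assume that, for some $A<\infty$ and $\theta\in(0,1]$,
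$$K(x,y)\le\log\frac1{d(x,y)}+A,\tag{K1}$$
$$|K(x,y)-K(x',y)|\le A\,d(x,x')^\theta\big(d(x,y)^{-\theta}+d(x',y)^{-\theta}\big).\tag{K2}$$
Only the upper bound on the Hölder exponent needs
$$K(x,y)\ge\log\frac1{d(x,y)}-A.\tag{K3}$$

**Example 4.** All three conditions hold if $K+\log d$ is $\theta$-Hölder. They hold with $\theta=1$ if $K+\log d$ is bounded and $|\nabla_xK|\le C/d$. The latter case includes the suitably normalized kernel of $(1-\Delta)^{-n}$.

For $0<\gamma'<\gamma_c$ let $M^{\gamma'}$ be the chaos of $\gamma'h$ with expectation $V$ [Kah, Sh], so that $M=M^\gamma$. We use two results of Shamov.

- **(S1)** [Sh, Theorem 17]. For measurable $F\ge0$,
$$\mathsf E\int F(h,x)\,M^{\gamma'}(dx)=\int\mathsf EF\big(h+\gamma'K(x,\cdot),x\big)\,V(dx).$$
- **(S2)** [Sh, Lemma 34]. Let $N$ be a subcritical chaos of a field $\tilde h$ that depends linearly on $h$. For $V$-almost every $x$, almost surely, the shift in (S1) multiplies $N(dy)$ by $\exp[\gamma'\operatorname{Cov}(h(x),\tilde h(y))]$.

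For $r\in(0,1]$ fix a maximal $r$-separated set $N_r\subset X$ and its Voronoi partition. The cell of $z\in N_r$ lies between $B(z,r/2)$ and $B(z,r)$. Let $h_r(y)$ be the $V$-average of $h$ over the cell containing $y$. Define $M_r$ by (1) with $h_r$ in place of $h$, and put $M_0:=M$.

Write $K_r(x,y):=\operatorname{Cov}(h(x),h_r(y))$ and $K_{rr}(x,y):=\operatorname{Cov}(h_r(x),h_r(y))$. The average of $d(x,\cdot)^{-\theta}$ over the cell of $y$ is at most $C(d(x,y)\vee r)^{-\theta}$. Hence (K2) gives
$$|K_r-K_{rr}|(x,y)\le C\Big(\frac r{d(x,y)\vee r}\Big)^\theta,\qquad|K-K_{rr}|(x,y)\le C\Big(\frac r{d(x,y)}\Big)^\theta.\tag{3}$$

**Lemma 5.** *Let $q<0$ or $1<q<\gamma_c^2/\gamma^2$, and put $\xi(q):=(2n+\frac{\gamma^2}2)q-\frac{\gamma^2}2q^2$. For $\rho\in(0,1]$ and $0\le r\le\rho$,*
$$\mathsf E\,M_r(B(x,\rho))^q\le C\rho^{\xi(q)}.$$

*Proof.* For $r>0$, (K1) gives $K_{rr}\le\log\frac1{d\vee r}+C$. In a chart the bound then follows from Kahane's convexity inequality and the classical moment bounds for logarithmic fields on $\mathbb R^{2n}$ cut off at scale $r$ ([Kah], [RV, Section 2]).

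Now let $B=B(x,\rho)$, and let $F$ be a bounded continuous function of finitely many variables $h(f)$. Cell averages of an $L^2$ function converge to it in $L^2$. So (S1) and the Cameron–Martin formula give $\mathsf E[FM_r(B)]\to\mathsf E[FM(B)]$ as $r\to0$. Since $M_r(B)$ is bounded in $L^{\gamma_c/\gamma}$, it converges to $M(B)$ weakly in that space. The convex functional $Z\mapsto\mathsf EZ^q$ on nonnegative variables is weakly lower semicontinuous, which gives the case $r=0$. ∎

In particular $M(X)>0$ almost surely.

Let $\mathcal U(m,\rho)$ be the family of unions of at most $m$ balls $B(z,2\rho)$ with $z\in N_\rho$. It has at most $\exp(Cm\log\frac e\rho)$ members. For $U\in\mathcal U(m,\rho)$ let $U^*$ be the same union with the radii doubled.

For $q=\gamma_c/\gamma$ we have $1-1/q=\varepsilon$ and $(\xi(q)-2n)/q=\zeta$. So Hölder's inequality and Lemma 5 give, for $0\le r\le\rho$,
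$$\mathsf E\max_{U\in\mathcal U(m,\rho)}M_r(U^*)\le m^\varepsilon\Big(\sum_{z\in N_\rho}\mathsf EM_r(B(z,4\rho))^q\Big)^{1/q}\le Cm^\varepsilon\rho^\zeta.\tag{4}$$

### 2.2 Quasi-psh functions

Fix finitely many holomorphic charts, each defined near $\overline{\mathbb B}_5$, whose balls $\mathbb B_1$ cover $X$. In each chart fix a smooth potential $p\le0$ of $\omega$. A function $u$ is *$\omega$-psh* if $\hat u:=u+p$ is psh, and not identically $-\infty$, in every chart.

**Definition 6.** The *Lelong number of $u$ at scale $\delta$* is
$$\nu_u(x,\delta):=\delta^{2-2n}\int_{B(x,\delta)}\omega_u\wedge\omega^{n-1}.$$
For a finite measure $\mu$ and $\tau>0$ put
$$[\mu]_\tau:=\sup_{u\ \omega\text{-psh}}\ \sup_{0<\delta\le1}\delta^{-\tau}\int\nu_u(x,\delta)\,\mu(dx).$$

The functions $\nu_u(\cdot,\delta)$ are lower semicontinuous. Therefore $[\cdot]_\tau$ is a supremum of countably many weakly continuous linear functionals.

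For $x\in\mathbb B_2$ and $s\le2$, let $a_s(x)$ be the average of $\hat u$ over the Euclidean ball of radius $s$ about $x$. Let $\mathfrak m(x,s)$ be the mass of $\Delta\hat u$ in that ball. The measure $\Delta\hat u$ is comparable to $\omega_u\wedge\omega^{n-1}$. The average $a_s(x)$ is convex and increasing in $\log s$, and tends to $\hat u(x)$ as $s\to0$. Green's formula gives
$$c\,\mathfrak m(x,s/2)\le s^{2n-1}\partial_sa_s(x)\le C\,\mathfrak m(x,s).\tag{5}$$

If $\sup u=0$, then $a_2\le0$, and $a_1\ge-C$ by (A2) of the Appendix. Convexity and (5) then give, for $s,\delta\le1$,
$$a_s(x)\ge-C\log\frac es,\qquad\nu_u(x,\delta)\le C_0.\tag{6}$$

## 3 Main results

### 3.1 General position

**Theorem 7.** *Let $T\subset X$ be a Borel set, $m\ge1$ an integer, $\rho\in(0,1]$ and $r:=\rho m^{-1/\theta}$. With probability at least $1-e^{-m}$ there is $U\in\mathcal U(m,\rho)$ such that*
$$M(T\setminus U)\le C\,M_r(T).$$
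*The constant does not depend on $T$, $m$ or $\rho$.*

Call a Borel set $T$ *$\ell$-thin* if $V(T\cap B(x,r))\le\ell^2r^{2n-2}$ for all $x\in X$ and $r\le1$. The model is a tube of width $\ell$ around a complex hyperplane.

**Corollary 8.** *Let $\ell\in(0,1]$, and let $\mathcal T$ be a family of at most $e^m$ sets, each $\ell$-thin. For every $\eta>0$,*
$$\mathsf E\max_{T\in\mathcal T}M(T)\le C\,\ell^{-\eta}\,m^\varepsilon\,(\ell m^{1/\theta})^\sigma.$$

### 3.2 Averaged Lelong numbers

Put
$$\Lambda:=(n+1)\varepsilon+\sigma\Big(\frac32+\frac{n+1}\theta\Big),\qquad\tau_\gamma:=\frac\sigma{\max(1,\Lambda)}.$$
Then $0<\tau_\gamma<1$, and $\tau_\gamma=\zeta$ whenever $\Lambda\le1$.

**Theorem 9.** *For every $0<\tau<\tau_\gamma$ we have $\mathsf E[M]_\tau\le C$.*

**Theorem 10.** *Let $\tau\in(0,1]$, and let $\mu$ be a probability measure with $[\mu]_\tau\le B$. There is a unique continuous $\omega$-psh function $\varphi$ with $\omega_\varphi^n=\mu$ and $\sup\varphi=0$. For every $0<\alpha<\tau/n$ its $C^\alpha$ norm is bounded in terms of $(X,\omega)$, $\tau$, $\alpha$ and $B$.*

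The set of probability measures with $[\mu]_\tau\le B$ is weakly compact. On this set
$$\mu\mapsto\varphi\in C^\alpha\text{ is continuous for every }\alpha<\tau/n.\tag{7}$$
Indeed, the solutions are precompact in $C^\alpha$ by the bound for a larger exponent. Their limits are identified by (A1) and uniqueness.

### 3.3 The random Kähler potential

**Theorem 11.** *Almost surely (2) has a unique continuous $\omega$-psh solution $\varphi$, and $\varphi$ is a measurable function of $h$. The exponent $\alpha_*:=\sup\{\alpha<1:\varphi\in C^\alpha\}$ satisfies $\alpha_*\ge\tau_\gamma/n$. Under (K3) it also satisfies $\alpha_*\le\zeta/n$, so that*
$$\alpha_*=2(1-\gamma/\gamma_c)^2\qquad\text{whenever }\Lambda\le1.$$

If $\varepsilon\le\sqrt\theta/(4n)$, then $\Lambda\le\frac12+\frac7{16}$, so Theorem 3 follows. For $n=2$ and $\theta=1$ the condition $\Lambda\le1$ reads $\gamma\ge\frac56\gamma_c$.

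*Proof.* Everything except the upper bound follows from Theorems 9 and 10 and from (7).

Fix $\gamma'<\gamma_c$ and $\eta>0$. Apply Lemma 5 with a small negative $q$, and then the Borel–Cantelli lemma. For each fixed $x$, almost surely $M(B(x,\rho))\ge\rho^{2n+\gamma^2/2+\eta}$ for all small dyadic $\rho$.

By (S2) and (K3), the shift by $\gamma'K(x,\cdot)$ multiplies this mass by at least $c\rho^{-\gamma\gamma'}$. Hence by (S1), almost surely $M^{\gamma'}$-almost every $x$ satisfies
$$M(B(x,\rho))\ge c\rho^{2n+\gamma^2/2-\gamma\gamma'+\eta}$$
for all small dyadic $\rho$. Such points exist because $M^{\gamma'}\ne0$.

If $\varphi\in C^\alpha$, then (A1) gives $M(B(x,\rho))=O(\rho^{n\alpha})$. Letting $\gamma'\uparrow\gamma_c$ and $\eta\downarrow0$ along sequences gives $n\alpha\le\zeta$. ∎

**Theorem 12.** *Let $0<\alpha<\tau_\gamma/n$, and let $\varphi_j$ solve (2) with $M^{(j)}$ in place of $M$.*

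1. *If $M^{(j)}=\mathsf E[M\mid\mathcal F_j]$ for a filtration that generates $\sigma(h)$, then $\varphi_j\to\varphi$ in $C^\alpha$ almost surely.*
2. *Let $M^{(j)}$ be the chaoses, with parameter $\gamma$, of fields satisfying (K1) and (K2) with common constants. If $M^{(j)}\to M$ weakly in probability, then $\varphi_j\to\varphi$ in $C^\alpha$ in probability.*

*Proof.* Fix $\tau\in(n\alpha,\tau_\gamma)$. In the first case $M^{(j)}\to M$ weakly almost surely. Moreover $[M^{(j)}]_\tau\le\mathsf E\big[[M]_\tau\mid\mathcal F_j\big]$, which is almost surely bounded in $j$. In the second case the variables $[M^{(j)}]_\tau$ are tight by Theorem 9. In both cases $M^{(j)}(X)\to M(X)>0$, and (7) applies. ∎

The first case includes the partial sums of any expansion of $h$ in smooth functions with independent Gaussian coefficients. The forms $\omega_{\varphi_j}$ are then Yau's smooth Kähler metrics, and their limit does not depend on the expansion.

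Suppose now that the class of $\omega$ is a multiple of the first Chern class of an ample line bundle $\mathcal L$. By [BBGZ, Theorem 7.1], if $\mu=\omega_\varphi^n$ has finite energy, in particular if $\varphi$ is bounded, then Donaldson's $\mu$-balanced Bergman metrics on $\mathcal L^k$ exist for large $k$. Their normalized curvature forms converge weakly to $\omega_\varphi$. This gives:

**Corollary 13.** *For every $\gamma<\gamma_c$, the Bergman metrics balanced with respect to $M/M(X)$ almost surely converge to $\omega_\varphi$ as currents.*

## 4 Proof of Theorem 7 and Corollary 8

*Proof of Theorem 7.* We may assume $V(T)>0$. Let $S\subset T^m$ be the set of $\rho$-separated tuples. Apply (S1) to the $m$ variables in turn, each time using (S2) for both $M$ and $M_r$. This gives
$$\mathsf E\frac{M^{\otimes m}(S)}{M_r(T)^m}=\int_Se^{\gamma^2\sum_{i<j}K(x_i,x_j)}\ \mathsf E\Big(\int_Te^{\gamma^2\sum_iK_r(x_i,y)}M_r(dy)\Big)^{-m}\,dV^{\otimes m}.\tag{8}$$
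By the Cameron–Martin formula, (8) also holds with $M_r^{\otimes m}(S)$ on the left, if both $K$ and $K_r$ are replaced by $K_{rr}$ on the right.

We compare the two formulas. For a tuple in $S$ and any $y$, at most one $x_i$ lies in $B(y,\rho/2)$. Since $(r/\rho)^\theta=1/m$, (3) gives
$$\sum_i|K_r-K_{rr}|(x_i,y)\le C,\qquad\sum_{i<j}|K-K_{rr}|(x_i,x_j)\le Cm.$$
Therefore
$$\mathsf E\frac{M^{\otimes m}(S)}{M_r(T)^m}\le C^m\,\mathsf E\frac{M_r^{\otimes m}(S)}{M_r(T)^m}\le C^m.$$

Any union of at most $m$ balls of radius $\rho$ lies in a member of $\mathcal U(m,\rho)$. Choosing the points of a tuple one at a time, we get
$$M^{\otimes m}(S)\ge\Big(\min_{U\in\mathcal U(m,\rho)}M(T\setminus U)\Big)^m.$$
By Markov's inequality, the minimum exceeds $eCM_r(T)$ with probability at most $e^{-m}$. ∎

*Proof of Corollary 8.* Put $\rho_*:=\ell m^{1/\theta}\ge\ell$. Since $\mathsf EM(X)=1$, we may assume $\rho_*<1$. We apply Theorem 7 repeatedly inside the balls that it deletes.

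Fix an integer $J>4/\eta$. Let $L:=\lceil C_1\log\frac e\ell\rceil$ with $C_1$ large. For $0\le j\le J$ put
$$\rho_j:=\rho_*^{j/J},\qquad m_j:=mL^j,\qquad r_j:=\rho_jm_j^{-1/\theta}.$$
Let $\mathcal U_0:=\{X\}$, with $X^*:=X$, and let $\mathcal U_j:=\mathcal U(m_j,\rho_j)$ for $j\ge1$.

For large $C_1$ there are at most $e^{m_j/2}$ pairs $(T,U)\in\mathcal T\times\mathcal U_{j-1}$. Apply Theorem 7 to every $T\cap U$, with parameters $m_j,\rho_j$. Outside an event $\mathcal B$ of probability at most $Je^{-L/2}$, each such pair has some $U'\in\mathcal U_j$ with
$$M(T\cap U)\le CM_{r_j}(T\cap U)+M(T\cap U').$$

The density of $M_{r_j}$ is constant on cells, and every cell that meets $U$ lies in $U^*$. So thinness gives $M_{r_j}(T\cap U)\le C(\ell/r_j)^2M_{r_j}(U^*)$. Iterating, we obtain outside $\mathcal B$
$$\max_TM(T)\le C\sum_{j=1}^J\Big(\frac\ell{r_j}\Big)^2\max_{U\in\mathcal U_{j-1}}M_{r_j}(U^*)+\max_{U\in\mathcal U_J}M(U).$$

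We have $\ell/r_j=L^{j/\theta}\rho_*/\rho_j$. By (4) and $\sigma=\min(\zeta,2)$, the $j$-th term has expectation at most
$$CL^Cm^\varepsilon(\rho_*/\rho_j)^\sigma\rho_{j-1}^\sigma=CL^Cm^\varepsilon\rho_*^{\sigma-\sigma/J}\le C\ell^{-\eta}m^\varepsilon\rho_*^\sigma.$$
The last term obeys the same bound by (4).

Finally, Hölder's inequality and Lemma 5 give $\mathsf E[M(X);\mathcal B]\le C\,\mathsf P(\mathcal B)^\varepsilon$. For large $C_1$ this is at most $C\ell^2\le C\rho_*^\sigma$. ∎

## 5 Proof of Theorem 9

We first put the sets of large Lelong number into a small family of tubes. The passage from psh to holomorphic functions follows Demailly [Dem].

**Lemma 14.** *Let $\delta$ be small and $0<\lambda\le C_0$. There are an integer $1\le D\le C\lambda^{-1}\log^2\frac1\delta$ and a family of at most $\exp(CD^{n+1})$ sets, each $CD^{3/2}\delta$-thin, with the following property. For every $\omega$-psh $u$, the set $\{\nu_u(\cdot,\delta)\ge\lambda\}$ lies in a member of the family.*

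*Proof.* It suffices to treat $E:=\{\nu_u(\cdot,\delta)\ge\lambda\}\cap\mathbb B_1$ in one chart, and then take unions over the charts. Normalize $\sup u=0$. By (5), for $s=C\delta$ with a suitable $C$,
$$a_{2s}(x)-a_s(x)\ge c\lambda\qquad(x\in E).\tag{9}$$

*A holomorphic function.* Let $k:=C_2\lambda^{-1}\log\frac1\delta\ge1$, with $C_2$ large. Cover $\mathbb B_2$ by $N\le C\delta^{-2n}$ closed balls of radius $s/2$, and let $y_i$ maximize $\hat u$ on the $i$-th ball. By (A5) there are holomorphic functions $f_i$ on $\mathbb B_5$ with
$$f_i(y_i)=e^{k\hat u(y_i)},\qquad\int_{\mathbb B_5}|f_i|^2e^{-2k\hat u}\le C.$$

Let $f=\sum c_if_i$, with the $c_i$ independent and uniform in the unit disc. For each $i$, the inequality $|f(y_i)|\ge(2N)^{-1/2}e^{k\hat u(y_i)}$ fails with probability at most $1/(2N)$. Fix coefficients for which it holds for all $i$. Then $\int|f|^2e^{-2k\hat u}\le CN^2$. Since $\hat u\le0$, also $|f|\le CN$ on $\mathbb B_4$.

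Let $x\in E$. Some $y=y_i$ has $|y-x|\le3s$ and $\hat u(y)\ge a_{2s}(x)$, so
$$\log|f(y)|\ge ka_{2s}(x)-C\log\tfrac1\delta.$$
The sub-mean value inequality for $\log|f|$ and Jensen's inequality give
$$\log|f(x)|\le ka_s(x)+C\log\tfrac1\delta.$$
By (9) and the choice of $k$ we get $|f(y)|\ge8|f(x)|$. By (6) we also get $|f(y)|\ge e_0:=\exp(-Ck\log\frac1\delta)$.

*A polynomial from a finite list.* For $D=\lceil C_3k\log\frac1\delta\rceil$ with $C_3$ large, the Taylor polynomial of $f$ of degree $D$ is within $CN2^{-D}\le e_0/16$ of $f$ on $\mathbb B_2$. The polynomials of degree at most $D$ form a space of real dimension at most $2(D+1)^n$. So those bounded by $2CN$ on $\mathbb B_2$ have an $e_0/16$-net, in the supremum norm, with at most $\exp(CD^{n+1})$ elements. The net does not depend on $u$.

Choose $P$ in the net with $|P-f|\le e_0/8$ on $\mathbb B_2$. For $x,y$ as above, $P(y)\ne0$ and $|P(y)|\ge3|P(x)|$.

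Put $w:=3sD$. Suppose that $P$ had no zero within distance $w$ of $x$. Factoring $P$ on the complex line through $x$ and $y$ would give $|P(y)/P(x)|\le(1+1/D)^D<3$. Hence $E$ lies in the closed $w$-neighbourhood of $Z:=\{P=0\}$.

*Thinness.* Let $r\ge w$. By (A7), a $2w$-separated subset of $Z$ in a ball of radius $2r$ has at most $CD(r/w)^{2n-2}$ points. So the neighbourhood meets each ball of radius $r$ in volume at most $CDw^2r^{2n-2}$. For $r<w$ this bound is trivial. Since $\sqrt D\,w\le CD^{3/2}\delta$, the lemma follows. ∎

*Proof of Theorem 9.* Fix $\eta>0$. Let $\mathcal T_\lambda$ be the family of Lemma 14. Apply Corollary 8 with $m=\lceil CD^{n+1}\rceil$ and $\ell=CD^{3/2}\delta$. If $\ell>1$, use the bound $\mathsf EM(X)=1$ instead. Since $m^\varepsilon(\ell m^{1/\theta})^\sigma$ is comparable to $\delta^\sigma D^\Lambda$,
$$\mathsf E\max_{T\in\mathcal T_\lambda}M(T)\le C\delta^{-\eta}\min(1,\delta^\sigma\lambda^{-\Lambda})\le C\delta^{\tau_\gamma-\eta}\lambda^{-1}.$$
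The last step uses $\lambda\le C_0$ if $\Lambda\le1$, and $\min(1,z)\le z^{1/\Lambda}$ if $\Lambda>1$.

By (6), $\nu_u\le\delta^2+2\sum_\lambda\lambda\mathbf 1\{\nu_u\ge\lambda\}$, where $\lambda$ runs over the $O(\log\frac1\delta)$ powers of $2$ in $[\delta^2/2,C_0]$. Therefore
$$\mathsf E\sup_u\int\nu_u(x,\delta)\,M(dx)\le C\delta^{\tau_\gamma-2\eta}.$$
For $\delta$ bounded away from $0$ this follows directly from (6).

Choose $2\eta<\tau_\gamma-\tau$, multiply by $\delta^{-\tau}$, and sum over dyadic $\delta$. This suffices because $\nu_u(x,\delta')\le4^n\nu_u(x,\delta)$ for $\delta/2\le\delta'\le\delta$. ∎

## 6 Proof of Theorem 10

### 6.1 Outline

As in [DDG+], we compare $\varphi$ with its Kiselman transform $\Phi$ at scale $\delta$. The bound $\Phi-\varphi\le C\delta^\beta$ implies $\varphi\in C^\beta$. By Kołodziej's iteration it is enough to prove this bound outside a set of small measure. Chebyshev's inequality does that for a small $\beta$.

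To raise $\beta$ to $\tau/n$, we show that successive level sets of $\Phi-\varphi$ lose a power of $\delta$ in measure. On these sets a smoothing of $\omega_\varphi$ has large trace. We multiply it by $\omega_v^{n-1}$, where the volume of $\omega_v$ is concentrated near the next level set. The hypothesis on $[\mu]_\tau$ bounds the trace of $\omega_v$ from above, and this forces the product to be large. Pairing an auxiliary solution of Yau's equation with a trace inequality is a device from Popovici [Pop].

In this section the constants, and the meaning of "small $\delta$", may also depend on $B$.

### 6.2 Key lemmas and proof of Theorem 10

Integrating (5) gives, for every $\omega$-psh $u$ and small $s$,
$$\int_{\mathbb B_1}(a_s-\hat u)\,d\mu\le Cs^\tau.\tag{10}$$
If $\sup u=0$, then by (6) we have $a_s-\hat u>1$ wherever $\hat u<-C\log\frac es-1$. Hence $\mu\{u<-z\}\le Ce^{-cz}$ for $z\ge0$. By (A2), $\mu\le C\operatorname{Cap}^4$. By (A3), the continuous solution $\varphi$ exists, is unique, and satisfies $|\varphi|\le C$.

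Given $\beta\in(0,1)$ and a small $\delta$, put
$$t:=\delta^\beta,\qquad\varphi_s(x):=\max_{d(x,y)\le s}\varphi(y),\qquad\Phi:=\inf_{0<s\le\delta}\Big(\varphi_s+t\log\frac\delta s\Big),\qquad W:=\Phi-\varphi.$$
Then $0\le W\le\varphi_\delta-\varphi$. Since $d$ is a geodesic distance, every modulus of continuity of $\varphi$ is also one of $\varphi_s$, and hence of $\Phi$.

**Lemma 15.** *Suppose that for some constant $\Gamma$ we have $\mu\{W>\Gamma t\}\le\Gamma t^{2n}$ for all small $\delta$. Then $\|\varphi\|_{C^\beta}\le C(\Gamma)$.*

**Lemma 16.** *We have $\|\varphi\|_{C^{\beta_0}}\le C$ for $\beta_0:=\tau/(4n+2)$.*

**Claim 17.** *Fix $\alpha_1\in(\beta_0,\tau/n)$. There is $\eta=\eta(n,\tau,\alpha_1)>0$ with the following property. Suppose that $\|\varphi\|_{C^\alpha}\le C$ and $\beta_0\le\alpha<\beta\le\min(\alpha+\eta,\alpha_1)$. Then for a large constant $\Gamma$ and all small $\delta$, the sets $G_j:=\{W>j\Gamma t\}$ satisfy*
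$$\mu(G_{j+1})\le\delta^{(\tau-n\alpha_1)/2}\,\mu(G_j)\qquad(j\ge1).$$

*Proof of Theorem 10.* Start from Lemma 16. In the setting of Claim 17, $\mu(G_J)\le\delta^{2n}\le t^{2n}$ for some $J$ independent of $\delta$. So Lemma 15 improves the exponent from $\alpha$ to $\beta$. After finitely many steps we reach $\alpha_1$, which can be taken arbitrarily close to $\tau/n$. ∎

### 6.3 Stability and gluing

The next two lemmas are forms of Kołodziej's iteration [Ko1] and of Richberg's gluing [Ric].

**Lemma 18.** *Let $u,\psi$ be continuous and $\omega$-psh, with $\operatorname{osc}\psi\le L$. Suppose that the restriction of $\omega_u^n$ to $\{u<\psi\}$ is at most $L\operatorname{Cap}^4$ and has mass $F_0\le c(L)$. Then $\psi-u\le C(L)F_0^{1/(2n)}$.*

*Proof.* Add a constant to both functions so that $-L\le\psi\le0$. For $s\ge0$ put $F(s):=\omega_u^n\{u<\psi-s\}$.

Let $r\in(0,1]$, and let $v$ be $\omega$-psh with $-1\le v\le0$. The set $\{u<(1-r)\psi+rv-s-rL\}$ lies between $\{u<\psi-s-(L+1)r\}$ and $\{u<\psi-s\}$. The comparison principle on this set gives
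$$r^n\operatorname{Cap}\{u<\psi-s-(L+1)r\}\le F(s).\tag{11}$$
Hence $F(s+(L+1)r)\le Lr^{-4n}F(s)^4$. For $r=L^{1/(4n)}F(s)^{1/(2n)}$ the right-hand side is $F(s)^2$.

Iterating from $s=0$, we find $s_\infty\le C(L)F_0^{1/(2n)}$ with $F(s_\infty)=0$. By (11), for $s>s_\infty$ the open set $\{u<\psi-s\}$ has zero capacity, so it is empty. ∎

**Lemma 19.** *Let $f$ be continuous on $X$ with $|f|\le C$, and let $0<\epsilon\le1$. Suppose that on the ball $\mathbb B_2$ of each chart there is a continuous $\omega$-psh $u_i$ with $|u_i-f|\le\epsilon$. Then there is a continuous $\omega$-psh $\psi$ on $X$ with $|\psi-f|\le C\epsilon$.*

*Suppose also that $G$ is open and $\omega_{u_i}\wedge\omega^{n-1}\ge bV$ on $G\cap\mathbb B_2$ for all $i$. Then $\omega_\psi\wedge\omega^{n-1}\ge cbV$ on $G$.*

*Proof.* Take smooth functions $-3\le\vartheta_i\le0$, equal to $0$ on $\mathbb B_1$ and to $-3$ outside $\mathbb B_{3/2}$. Let $\tilde\psi:=\max_i(u_i+\epsilon\vartheta_i)$, where the maximum is over the functions defined at the given point.

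We have $\tilde\psi\ge f-\epsilon$, while the $i$-th term is at most $f-2\epsilon$ outside $\mathbb B_{3/2}$. So $\tilde\psi$ is locally the maximum of a fixed set of terms. Each term satisfies $(1+C\epsilon)\omega+i\partial\bar\partial(u_i+\epsilon\vartheta_i)\ge\omega_{u_i}$. Maxima preserve both plurisubharmonicity and lower bounds on the Laplacian. Take $\psi:=\tilde\psi/(1+C\epsilon)$. ∎

We apply this to $\Phi$. In each chart the function
$$u_i(x):=\inf_{0<s\le\delta}\Big(\max_{|y-x|\le s}\hat\varphi(y)+t\log\frac\delta s\Big)-p(x)$$
is continuous, and it is $\omega$-psh by (A6). Euclidean and Riemannian balls are comparable, and dividing $s$ by a constant costs $O(t)$. Also $p$ varies by $O(\delta)$ on these balls. Thus $|u_i-\Phi|\le Ct$, and Lemma 19 gives a continuous $\omega$-psh $\psi$ with
$$|\psi-\Phi|\le Ct.\tag{12}$$

### 6.4 Proof of Lemmas 15 and 16

*Proof of Lemma 15.* By (12), $\{\varphi<\psi-(\Gamma+C)t\}\subset\{W>\Gamma t\}$. Lemma 18, applied to $\varphi$ and $\psi-(\Gamma+C)t$, gives $W<\Gamma't$ everywhere for some constant $\Gamma'$.

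So at each point some $s\le\delta$ satisfies $(\varphi_s-\varphi)+t\log\frac\delta s\le\Gamma't$. Both terms are nonnegative, so $s\ge e^{-\Gamma'}\delta$. Hence $\varphi_{e^{-\Gamma'}\delta}-\varphi\le\Gamma'\delta^\beta$ on $X$ for all small $\delta$. This is the Hölder bound. ∎

*Proof of Lemma 16.* Let $a_s$ be the averages of $\hat\varphi$. Since $\varphi$ is bounded, for $x\in\mathbb B_1$ and $|y-x|\le C\delta$ we have
$$\hat\varphi(y)\le a_{\sqrt\delta}(y)\le a_{\sqrt\delta}(x)+C\sqrt\delta.$$
By (10), $\int(\varphi_\delta-\varphi)\,d\mu\le C\delta^{\tau/2}$. For $\beta=\beta_0$ this gives $\mu\{W>t\}\le C\delta^{\tau/2-\beta_0}=Ct^{2n}$, and Lemma 15 applies. ∎

### 6.5 Proof of Claim 17

Define two scales $\varrho\le\delta\le R$ by
$$\varrho^\alpha=t=\delta R^{\alpha-1}.$$
Both have the form $\delta^{1+O(\eta)}$, with implied constants depending only on $\beta_0$ and $\alpha_1$.

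*A function with large trace on $G_1$.* Let $a_s$ and $\mathfrak m$ refer to $\hat\varphi$, and let $x\in G_1\cap\mathbb B_2$. Some $y$ with $|y-x|\le C\delta$ has $\hat\varphi(y)-\hat\varphi(x)\ge(\Gamma-C)t$. Since $\varphi\in C^\alpha$,
$$\hat\varphi(y)\le a_R(y)\le a_R(x)+C\frac\delta RR^\alpha,\qquad a_\varrho(x)\le\hat\varphi(x)+C\varrho^\alpha.$$
Both error terms are $Ct$. So $a_R(x)-a_\varrho(x)\ge t$ if $\Gamma$ is large, and (5) gives $\mathfrak m(x,R)\ge ct\varrho^{2n-1}/R$.

In each chart, convolve $\hat\varphi$ with a smooth probability density that is supported in $\mathbb B_{2R}$ and is at least $cR^{-2n}$ on $\mathbb B_R$. Subtract $p$ and apply Lemma 19. We obtain a continuous $\omega$-psh $\psi'$ with
$$|\psi'-\varphi|\le CR^\alpha,\qquad\omega_{\psi'}\wedge\omega^{n-1}\ge bV\ \text{ on }G_1,\qquad b:=ct\varrho^{2n-1}R^{-2n-1}.\tag{13}$$

*An auxiliary equation.* Fix $j\ge1$ with $\mu(G_{j+1})>0$, and let $\mu'$ be $\mu$ conditioned on $G_{j+1}$. Let $\pi$ be the law of a $V$-uniform point of $B(x,\varrho)$, where $x$ has law $\mu'$.

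Choose a smooth positive probability density $g$ with $gV\ge c\pi$ and $g\le C\varrho^{-2n}$. For example, average smooth bumps of width $2\varrho$ over $\mu'$, add $1$, and normalize. By (A4) there is a smooth $v$ with $\omega_v>0$, $\omega_v^n=gV$ and $\sup v=0$.

Let $z:=C_4\log\frac1\delta$ with $C_4$ large. By (A2), the $L^2(V)$ norm of $g\mathbf 1\{v<-z\}$ is at most $\delta$. So the restriction of $\omega_v^n$ to $\{v<-z\}$ has mass at most $\delta$, and it gives any set $E$ mass at most $V(E)^{1/2}\le C\operatorname{Cap}(E)^4$. Lemma 18, applied to $v$ and the constant $-z$, gives
$$|v|\le C\log\tfrac1\delta.\tag{14}$$

Put $H:=\omega_v\wedge\omega^{n-1}/\omega^n$. The hypothesis $[\mu]_\tau\le B$, applied to $v$, gives
$$\int H\,d\pi\le C\varrho^{-2}\int\nu_v(x,\varrho)\,\mu'(dx)\le\frac{C\varrho^{\tau-2}}{\mu(G_{j+1})}.\tag{15}$$
The eigenvalues of $\omega_v$ with respect to $\omega$ have product $g$, and each is at most $nH$. So any $n-1$ of them have product at least $g/(nH)$. Hence every positive $(1,1)$-current $\Theta$ satisfies
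$$\Theta\wedge\omega_v^{n-1}\ge\frac g{nH}\,\Theta\wedge\omega^{n-1}.\tag{16}$$

*Comparison.* Let $\kappa:=\delta/(3R)$ and $\kappa':=t/\log\frac1\delta$. With $\psi$ from (12), consider the $\omega$-psh function
$$\chi:=(1-\kappa-\kappa')\psi+\kappa\psi'+\kappa'v.$$
We have $|\psi'-\psi|\le CR^\alpha$ and $\kappa R^\alpha=t/3$. So (12) and (14) give $|\chi-\Phi|\le Ct$. Also $W$ varies by at most $C\varrho^\alpha=Ct$ over distances up to $\varrho$. Neither constant depends on $\Gamma$ or $j$.

Therefore, for large $\Gamma$, the set
$$\Omega:=\{\varphi<\chi-(j+\tfrac12)\Gamma t\}$$
is contained in $G_j$ and contains the $\varrho$-neighbourhood of $G_{j+1}$. In particular $\pi(\Omega)=1$.

We now use, in order, the comparison principle, (16) together with (13), Jensen's inequality, and (15):
$$\begin{aligned}\mu(G_j)\ge\int_\Omega\omega_\chi^n&\ge\kappa\kappa'^{\,n-1}\int_\Omega\omega_{\psi'}\wedge\omega_v^{n-1}\\&\ge c\,\kappa\kappa'^{\,n-1}b\int\frac{d\pi}H\\&\ge c\,\kappa\kappa'^{\,n-1}b\,\varrho^{2-\tau}\,\mu(G_{j+1}).\end{aligned}$$

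The coefficient of $\mu(G_{j+1})$ is at least $c\,\delta^{n\beta-\tau+C'\eta}(\log\frac1\delta)^{1-n}$, where $C'$ depends only on $n$, $\tau$ and $\alpha_1$. Choose $\eta$ with $C'\eta<(\tau-n\alpha_1)/2$. Since $\beta\le\alpha_1$, the claim follows for small $\delta$. ∎

## A Appendix: results from pluripotential theory

The book [GZ2] is a general reference. For a Borel set $E\subset X$ put
$$\operatorname{Cap}(E):=\sup\{\omega_v^n(E):v\ \omega\text{-psh},\ -1\le v\le0\}.$$

**(A1)** [BT, Ko2]. For bounded $\omega$-psh functions the products $\omega_{u_1}\wedge\dots\wedge\omega_{u_n}$ are positive measures. They are multilinear and continuous under uniform convergence. The comparison principle holds:
$$\int_{\{u<v\}}\omega_v^n\le\int_{\{u<v\}}\omega_u^n.$$
By the Chern–Levine–Nirenberg inequality, $\omega_u^n(B(x,\rho))\le C(\operatorname{osc}_{B(x,C\rho)}\hat u)^n$ for small $\rho$.

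**(A2)** Suppose that $\mu\{u<-z\}\le Ce^{-cz}$ for all $z\ge0$ and all $\omega$-psh $u$ with $\sup u=0$. Then $\mu\le C_N\operatorname{Cap}^N$ for every $N\ge1$, where $C_N$ depends only on $N,c,C$ and $(X,\omega)$ [DN, Proposition 2.4 and its proof]. The measure $V$ satisfies the hypothesis, by the uniform form of Skoda's integrability theorem.

**(A3)** [Ko1, Ko2]. If a probability measure satisfies $\mu\le L\operatorname{Cap}^2$, there is a unique continuous $\omega$-psh $\varphi$ with $\omega_\varphi^n=\mu$ and $\sup\varphi=0$. Moreover $|\varphi|\le C(L)$.

**(A4)** [Yau]. If $\mu$ has a smooth positive density, then $\varphi$ is smooth and $\omega_\varphi>0$.

**(A5)** [OT]. If $u$ is psh on $\mathbb B_5$ and $u(y)>-\infty$, there is a holomorphic $f$ with $f(y)=e^{u(y)}$ and $\int_{\mathbb B_5}|f|^2e^{-2u}\le C(n)$.

**(A6)** [Kis]. Let $F(x,z)$ be psh on the product of a ball and a half-plane $\{\operatorname{Re}z<a\}$, and independent of $\operatorname{Im}z$. Then $\inf_zF(x,z)$ is psh or identically $-\infty$. This applies to $F=\max_{|y-x|\le|e^z|}u(y)-t\operatorname{Re}z$ for continuous psh $u$.

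**(A7)** (Lelong's inequalities.) Let $Z\subset\mathbb C^n$ be the zero set of a nonzero polynomial of degree at most $D$. Its $(2n-2)$-dimensional area in a ball of radius $r$ is at most $CDr^{2n-2}$. If the ball is centered on $Z$, the area is at least $cr^{2n-2}$.
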